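\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,stmaryrd,cite}
\usepackage{float,algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\vn}{\circledast}
\newcommand{\cn}{\boxast}
\newcommand{\Bh}{\mathfrak{B}}
\newcommand{\Er}{\mathfrak{E}}
\newcommand{\dc}{\mathsf{c}}
\newcommand{\dw}{\mathsf{w}}
\newcommand{\dx}{\mathsf{x}}
\newcommand{\dy}{\mathsf{y}}
\newcommand{\dz}{\mathsf{z}}

\begin{document}

\title{LDPC Codes with Nested Spatial Coupling\\ Reach Capacity with Three Messages per Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the erasure channel, low-density parity-check (LDPC) codes at gap $\epsilon$ to capacity can be decoded with $O(\ln(1/\epsilon))$ operations per bit. Khandekar and McEliece conjectured in 2001 that on other channels the cost of message passing grows like $\epsilon^{-1}\ln(1/\epsilon)$, because each edge has to be updated about $1/\epsilon$ times. We show that the optimal cost for LDPC codes is $\Theta(\ln(1/\epsilon))$ on every binary memoryless symmetric channel with capacity in $(0,1)$. Our codes are obtained by applying spatial coupling repeatedly, on nested time scales. They have no punctured variables, they depend on the channel only through its capacity, they are encoded with one addition per edge, and sum-product decoding succeeds with three messages per edge. We also show that the conjectured order is a true lower bound for the classical irregular and randomly coupled ensembles under flooding or windowed decoding. This was known only for erasures, under a condition on the degrees. Both proofs rest on telescoping sums of entropies along density evolution.
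\end{abstract}

\section{Introduction}
\IEEEPARstart{L}{ow-density} parity-check (LDPC) codes were introduced by Gallager \cite{Gallager}, together with their message-passing decoders. On the binary erasure channel (BEC), the price of approaching capacity with these codes is known. The ensembles of \cite{LMSS,Shokrollahi} reach a gap $\epsilon$ with $O(\ln(1/\epsilon))$ edges per bit, and their decoder uses each edge once. No linear code has a sparser parity-check matrix, on the BEC or on any other binary memoryless symmetric (BMS) channel \cite{Gallager,SU}.

On a noisy channel, messages improve gradually and the decoder returns to each edge many times. Khandekar and McEliece \cite{KM} conjectured that the cost per bit then grows like $\epsilon^{-1}\ln(1/\epsilon)$. The logarithm counts the edges and the factor $1/\epsilon$ counts the passes over them. The conjecture has been read both as an achievable bound and as a necessary one, see \cite{SW,SG,KRI}. The matching condition of \cite{MMRU} supports it heuristically. Sason and Wiechman \cite{SW} proved that $\Omega(1/\epsilon)$ iterations are needed on the BEC when a non-vanishing fraction of the variables has degree two. To our knowledge, neither reading has been settled for LDPC codes on any other channel.

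Spatial coupling \cite{FZ} gives LDPC ensembles that achieve the capacity of all BMS channels under belief propagation \cite{KRU,KYMP}. If punctured variables are allowed, it does so even with fixed degrees \cite{Kasai}. Barbier, Dia and Macris \cite{BDM}, building on \cite{YJNP}, established the underlying phenomenon of threshold saturation for sparse superposition codes on general memoryless channels. In their proof a chain of copies is pinned at its boundary, and the effect of shifting it is a telescoping sum, in which the details of the decoding front cancel. These results do not give a cheap decoder. The front slows down as the gap closes, and even a windowed decoder \cite{ISUW} updates each edge many times.

Outside the LDPC family, polar codes cost $O(\ln(1/\epsilon))$ operations per bit \cite{Arikan,GX}, and pruning lowers this to $O(\ln\ln(1/\epsilon))$ \cite{WD}. Their decoders work on many layers of variables that are never transmitted. They do not answer the question for message passing on a sparse parity-check matrix.

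In this work we answer that question. We construct LDPC ensembles with $O(\ln(1/\epsilon))$ edges per bit that come within $\epsilon$ of capacity, on all BMS channels of a given capacity, with \emph{three messages per edge} (Section~\ref{sec:saturation}, Theorem~\ref{th:main}). The optimal cost per bit is therefore $\Theta(\ln(1/\epsilon))$ on every BMS channel with capacity in $(0,1)$ (Corollary~\ref{cor:main}). Thus the conjectured bound is achievable, and it is exponentially larger than necessary. We also identify a setting in which it is necessary. If the neighbours of each node have independent and identically distributed types, and checks are updated as a whole, then a check that is updated $T$ times delivers at most $T/(T+1)$ bits (Theorem~\ref{th:lower}). This gives the lower bound $\Omega(\epsilon^{-1}\ln(1/\epsilon))$ for irregular and randomly coupled ensembles, with no condition on the variable degrees.

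Our strategy rests on the combination of superposition, a pinned chain as in \cite{BDM}, and a telescoping sum over shifts. We use it once for each of $O(\ln(1/\epsilon))$ layers. A layer is a coupled chain of simple blocks. Each \emph{single step} of its decoding wave contains the complete decoding of a chain of the next layer. Averaging over shifts shows that the next layer sees a channel whose capacity is what the present layer has left unused. Several ingredients come from elsewhere. Staggering sequential decoders, so that an outer code sees the average of their channels, goes back to diagonal layering \cite{Foschini} and is the basis of the universal polar codes of Hassani and Urbanke \cite{HU}; that is the construction closest to ours. Coupled superposition of short codes appears in \cite{BMST}. Our blocks contain a product of parity checks of growing lengths, in the spirit of Elias \cite{Elias}, decoded by successive cancellation as in \cite{Arikan,Coskun}. The new point is that nesting these ingredients yields a parity-check matrix of optimal density, with no hidden variables, on which the whole decoder is one sum-product sweep.

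Section~\ref{sec:ensembles} defines the ensembles and Section~\ref{sec:algorithm} the decoder. Density evolution is carried out in Section~\ref{sec:de}, and the main theorem is proved in Section~\ref{sec:saturation}. Section~\ref{sec:lower} contains the lower bounds and Section~\ref{sec:conclusion} lists open problems.

\section{Code ensembles}\label{sec:ensembles}
Fix $h\in(0,1)$ and $0<\epsilon<1-h$. The codes are designed for all BMS channels of capacity at least $1-h$. Constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ depend only on $h$. An integer $k\ge5$, which controls the error probability, is chosen in Section~\ref{sec:saturation}. Set
\begin{equation}\label{eq:constants}
m=\lceil 2/h\rceil,\qquad m_i=m\,i(i+1)\quad(i\ge1),\qquad K=2\ln(12m).
\end{equation}

\subsection{The underlying block}
A \emph{block} has $b=m_1\cdots m_k$ binary variables $X_v$, indexed by $v\in\{1,\dots,m_1\}\times\dots\times\{1,\dots,m_k\}$. For $1\le i\le k+1$, a \emph{subarray of stage $i$} is obtained by fixing the first $i-1$ coordinates to values $v_l<m_l$. For $i\le k$, such a subarray is partitioned into \emph{lines of stage $i$}, along which only coordinate $i$ varies. The element of a line with $v_i=m_i$ is its \emph{pivot}.

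A variable with $v_i=m_i$ for some $i$ is the pivot of exactly one line, whose stage is the least such $i$. The other variables are called \emph{information variables}. Each variable lies on at most $k$ lines. We write $\theta b$ for the number of lines, so that
\begin{equation}\label{eq:theta}
\theta\le\sum_{i\ge1}\frac1{m_i}=\frac1m\le\frac h2 .
\end{equation}

A block of \emph{degree} $D$ has $b(D+\theta)$ \emph{slots}: $D$ \emph{repetition slots} for each variable and one \emph{parity slot} for each line. The slots are numbered in the fixed order in which Algorithm~\ref{alg:block} below visits them.

\subsection{The nested spatially coupled ensemble}
Starting from $I_1=1-h$, define
\begin{equation}\label{eq:recursion}
D_j=\lceil K/I_j\rceil,\qquad S_j=b(D_j+\theta),\qquad I_{j+1}=\frac{D_jI_j+\theta-h}{D_j+\theta}.
\end{equation}
We have $K\le D_jI_j\le K+1$. Together with \eqref{eq:theta}, this gives
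\begin{equation}\label{eq:decay}
0<I_{j+1}\le I_j-\frac{h}{2D_j}\le\Big(1-\frac{h}{2(K+1)}\Big)I_j .
\end{equation}
Let $d\ge1$ be the least integer with $I_{d+1}\le\epsilon/2$, and let $\Gamma=\lceil 2d/\epsilon\rceil$ be the chain length. By \eqref{eq:decay}, $d=O(\ln(1/\epsilon))$, uniformly in $k$.

A \emph{module} consists of variables, parity checks and \emph{ports}. A port is a set of variables, and its \emph{value} is their sum modulo two. One may think of it as a check that is not yet complete.

\begin{definition}[Coupled modules]\label{def:module}
The module $\mathcal M_{d+1}$ has no variables, no checks and $N_{d+1}=1$ empty port. For $j=d,\dots,1$, the random module $\mathcal M_j$ is built as follows.
\begin{enumerate}
\item Take $N_{j+1}$ \emph{lanes}, each a sequence of $\Gamma$ blocks of degree $D_j$. Their variables have \emph{level} $j$. Lane $a$ receives an independent uniform \emph{delay} $\phi_a\in\{0,\dots,S_j-1\}$, and its slots occupy, in order, the times $\phi_a+1,\dots,\phi_a+\Gamma S_j$.
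\item For each time $t\in\{S_j+1,\dots,\Gamma S_j\}$, add the variables and checks of an independent sample of $\mathcal M_{j+1}$, called \emph{child} $t$. Let $V_{a,t}$ be the value of port $a$ of this child. At all other times impose the \emph{pinning condition} $V_{a,t}=0$.
\item If the slot of lane $a$ at time $t$ is a repetition slot of the variable $v$, give $\mathcal M_j$ a port with value $X_v\oplus V_{a,t}$. If it is the parity slot of the line $\ell$, add the check
\begin{equation}\label{eq:check}
V_{a,t}\oplus\bigoplus_{v\in\ell}X_v=0 .
\end{equation}
\end{enumerate}
The $N_j=N_{j+1}\Gamma bD_j$ ports of $\mathcal M_j$ are numbered by lane, block and slot.
\end{definition}

At a time that has a child, every lane has a slot. Each port of each child is therefore used exactly once.

\begin{definition}[The code]\label{def:code}
Sample $\mathcal M_1$. For each of its ports add a new variable, of level $0$, and a check stating that this variable equals the value of the port. The code consists of all assignments that satisfy all checks. Every variable is transmitted. We write $n$ for the length and $E$ for the number of edges of the Tanner graph.
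\end{definition}

The numbers $n$ and $E$ do not depend on the delays. A check consists of a line or a variable of level $0$, followed by at most one variable from each higher level. Its degree is thus at most $W=m_k+d$. The \emph{pivot of a check} is the pivot of its line, or its variable of level $0$.

We also use \emph{random $Q$-lifts} of the Tanner graph. Each node is replaced by $Q$ copies, and each edge by an independent uniform perfect matching. Lifting increases the length and preserves the degrees.

\section{The message-passing algorithm}\label{sec:algorithm}
Messages are log-likelihood ratios (LLRs). Write $\alpha\boxplus\alpha'=2\tanh^{-1}(\tanh(\alpha/2)\tanh(\alpha'/2))$. Under the \emph{sum-product rules} all messages are initially zero. A variable sends on an edge the sum of its channel LLR and of the latest messages received on its other edges. A check sends the $\boxplus$-sum of the latest messages received on its other edges. A \emph{schedule} is a sequence of directed edges to be updated, fixed in advance. At the end, each bit is estimated from the sum of its channel LLR and all its incoming messages. We count messages and treat an operation on real numbers as one step.

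Algorithm~\ref{alg:block} decodes one block. Its \emph{inputs} are one LLR for each repetition slot, which is an observation of the corresponding port value. At each slot it pauses, \emph{offers} an LLR for the bit $V_{a,t}$, and resumes when it is given an estimate of that bit.

\begin{algorithm}[H]
\caption{Decoder of a block}\label{alg:block}
\begin{algorithmic}[1]
\For{each variable $v$}
\State $L_v\gets$ channel LLR of $v$
\For{each repetition slot of $v$, with input $\Lambda$}
\State offer $\Lambda\boxplus L_v$ and receive a bit $\hat V$
\State $L_v\gets L_v+(-1)^{\hat V}\Lambda$
\EndFor
\EndFor
\State \Call{Clean}{$1$, whole array}
\Statex
\Procedure{Clean}{$i,A$}\Comment{$A$ is a subarray of stage $i$}
\If{$i=k+1$}
\State decide the only variable $v\in A$ from the sign of $L_v$, and return
\EndIf
\For{each line $\ell=(\ell_1,\dots,\ell_{m_i})$ of stage $i$ in $A$}
\State $P_{\ell,q}\gets L_{\ell_q}\boxplus\dots\boxplus L_{\ell_{m_i}}$ for $q=m_i,\dots,1$
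\State offer $P_{\ell,1}$ and receive a bit $\sigma_\ell$\Comment{parity slot of $\ell$}
\EndFor
\For{$q=1,\dots,m_i-1$}
\State $L_{\ell_q}\gets L_{\ell_q}+(-1)^{\sigma_\ell}P_{\ell,q+1}$ for each of these lines
\State \Call{Clean}{$i+1$, $\{v\in A: v_i=q\}$}
\State $\sigma_\ell\gets\sigma_\ell\oplus\hat X_{\ell_q}$ for each of these lines
\EndFor
\State decide $\hat X_{\ell_{m_i}}\gets\sigma_\ell$ for each of these lines
\EndProcedure
\end{algorithmic}
\end{algorithm}

A module is decoded, given one input LLR per port, by running its lanes in step. At each time $t=1,2,\dots$, every lane with a slot at $t$ advances to its offer. If child $t$ exists, it is decoded recursively with these offers as its inputs, and the lanes receive its estimated port values $\hat V_{a,t}$. Otherwise they receive $0$. When all its blocks have finished, the module returns the estimates $\hat X_v\oplus\hat V_{a,t}$ of its own port values. The module $\mathcal M_{d+1}$ returns $0$.

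\begin{definition}[Hard sweep]
The \emph{hard sweep} decodes $\mathcal M_1$ with the channel LLRs of the variables of level $0$ as inputs. The returned values are the decisions for those variables.
\end{definition}

This procedure is message passing on the Tanner graph. To see it, list the members of a check as $u_1,\dots,u_g$: first the pivot, then the rest of the line in decreasing order, then the remaining variables by increasing level. The check takes part in the following exchanges and no others.
\begin{enumerate}
\item For $s=1,\dots,g$, the variable $u_s$ sends its current LLR, say $\lambda_s$. It has not yet heard from this check, so this is a sum-product message. The partial sums $\lambda_1\boxplus\dots\boxplus\lambda_s$ are the inputs, the offers and the numbers $P_{\ell,q}$ above.
\item For $s=g,\dots,1$, once $u_{s+1},\dots,u_g$ are decided, $u_s$ receives
\[
(-1)^{\hat X_{u_{s+1}}+\dots+\hat X_{u_g}}\,(\lambda_1\boxplus\dots\boxplus\lambda_{s-1}),
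\]
where an empty $\boxplus$-sum is $+\infty$. This is the sum-product message if a decision is represented by the LLR $\pm\infty$.
\item When $u_s$ is decided, it has heard from all its checks. It then sends its decision to each of them. We call this its \emph{final message}.
\end{enumerate}

\begin{definition}[Sum-product sweep]
The \emph{sum-product sweep} follows the same schedule, but computes the final messages by the sum-product rule as well. On a lift, all copies of an edge are updated together.
\end{definition}

Both sweeps send three messages per edge. By storing partial sums, both use a bounded number of operations per edge. The final message of a pivot to its own check is never used.

\section{Density evolution and entropy balance}\label{sec:de}
We use the standard calculus of symmetric LLR densities, see \cite[Ch.~4]{RU} and \cite[Sec.~II]{KYMP}. The laws of the sum and of the $\boxplus$-sum of independent LLRs are written $\dx\vn\dy$ and $\dx\cn\dy$. The point masses at $0$ and $+\infty$ are $\Delta_0$ and $\Delta_\infty$. For $L\sim\dx$ define the linear functionals
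\begin{gather*}
H(\dx)=\mathbb E\log_2(1+e^{-L}),\qquad \Bh(\dx)=\mathbb E\,e^{-L/2},\\
\Er(\dx)=\mathbb P(L<0)+\tfrac12\mathbb P(L=0),\qquad M_\kappa(\dx)=\mathbb E\tanh^{2\kappa}(L/2).
\end{gather*}
The channel has density $\dc$ and capacity $1-H(\dc)$. With $h_2$ the binary entropy function, all symmetric densities satisfy
\begin{gather}
H(\dx\vn\dy)+H(\dx\cn\dy)=H(\dx)+H(\dy),\label{eq:duality}\\
\Bh(\dx\vn\dy)=\Bh(\dx)\Bh(\dy),\qquad \Bh(\dx\cn\dy)\le\Bh(\dx)+\Bh(\dy),\label{eq:bhat}\\
\mathbb P(L\le0)\le\Bh(\dx)\le\min\{\sqrt{H(\dx)},\,2\sqrt{\Er(\dx)}\},\qquad H(\dx)\le h_2(\Er(\dx)),\label{eq:compare}\\
1-H(\dx)=\sum_{\kappa\ge1}\gamma_\kappa M_\kappa(\dx),\qquad M_\kappa(\dx\cn\dy)=M_\kappa(\dx)M_\kappa(\dy).\label{eq:moments}
\end{gather}
Here $\gamma_\kappa=1/(2\kappa(2\kappa-1)\ln2)$, and $\sum_\kappa\gamma_\kappa=1$.

By symmetry we may assume that the zero codeword is sent, ties being broken by fair coins. The \emph{genie-aided run} is the hard sweep in which every decision is replaced by the correct value $0$. All received bits are then $0$, so the LLRs inside a block depend only on its inputs and its own channel outputs.

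\subsection{Density evolution of the underlying block}
In the next two lemmas, a block of degree $D$ has i.i.d.\ inputs of density $\dw$, independent of its channel outputs. We write $\dw_s$ for the density of its offer at slot $s$ in the genie-aided run.

\begin{lemma}[Entropy balance]\label{lem:balance}
The offers satisfy
\[
\sum_{s=1}^{b(D+\theta)}H(\dw_s)\le b\,\big(DH(\dw)+H(\dc)\big).
\]
\end{lemma}
\begin{IEEEproof}
After $s$ of its repetition slots, a variable has an LLR of density $\dz_s=\dc\vn\dw^{\vn s}$. Its next offer has density $\dw\cn\dz_s$. By \eqref{eq:duality}, the entropies of these offers telescope:
\begin{equation}\label{eq:telescope}
\sum_{s=0}^{D-1}H(\dw\cn\dz_s)=\sum_{s=0}^{D-1}\big[H(\dw)+H(\dz_s)-H(\dz_{s+1})\big]=DH(\dw)+H(\dc)-H(\dz_D).
\end{equation}

At the first call of \textsc{Clean}, the $L_v$ are i.i.d.\ with density $\dz_D$. Suppose that a call $\textsc{Clean}(i,A)$ starts with i.i.d.\ LLRs of density $\dz$ on $A$. The LLRs passed to its $q$-th recursive call are computed from distinct lines. They are therefore i.i.d., with density
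\begin{equation}\label{eq:slice}
\dz\vn\dz^{\cn(m_i-q)}.
\end{equation}
We claim that the entropies of all offers made during this call sum to at most $|A|H(\dz)$. For $i=k+1$ there are no offers. For $i\le k$, downward induction bounds the sum by
\[
\frac{|A|}{m_i}\Big[H(\dz^{\cn m_i})+\sum_{s=1}^{m_i-1}H(\dz\vn\dz^{\cn s})\Big]=|A|H(\dz),
\]
where we used $H(\dz\vn\dz^{\cn s})=H(\dz)+H(\dz^{\cn s})-H(\dz^{\cn(s+1)})$. The parity slots thus contribute at most $bH(\dz_D)$. Adding \eqref{eq:telescope} for each of the $b$ variables proves the lemma.
\end{IEEEproof}

\begin{lemma}[Reliability]\label{lem:reliability}
Suppose that $D(1-H(\dw))\ge K$. Then the message that an information variable receives from its line of stage $i$ has $\Bh\le2^{-2^{i-1}}$. The LLR from which the variable is decided has $\Bh\le2^{-2^k}$.
\end{lemma}
\begin{IEEEproof}
By \eqref{eq:bhat} and \eqref{eq:compare}, $\Bh(\dz_D)\le H(\dw)^{D/2}\le e^{-K/2}=1/(12m)$. Put $B_0=1/(12m)$ and $B_i=m_iB_{i-1}^2$. By \eqref{eq:bhat} and \eqref{eq:slice}, every call of stage $i$ starts with $\Bh(\dz)\le B_{i-1}$, and its messages $P_{\ell,q+1}$ have $\Bh\le m_iB_{i-1}$.

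Let $\xi_i=3m_{i+1}B_i$. Then $\xi_0=1/2$, and $m_{i+1}\le3m_i$ gives $\xi_i\le9m_i^2B_{i-1}^2=\xi_{i-1}^2$. Hence $\xi_i\le2^{-2^i}$, which implies both bounds.
\end{IEEEproof}

\subsection{Density evolution of the coupled system}
The individual entropies $H(\dw_s)$ depend on the details of the channel, but the bound on their sum does not. The delays let the next level see only this sum.

\begin{lemma}[Averaging over shifts]\label{lem:shift}
Let $H(\dc)\le h$, and consider any module of level $j\le d$ in the genie-aided run.
\begin{enumerate}
\item[(i)] With respect to the channel noise and the delays, its inputs are i.i.d.\ with a symmetric density $\dw$ satisfying $H(\dw)\le1-I_j$. They are independent of all channel outputs and delays inside the module.
\item[(ii)] For fixed delays, its inputs are computed from pairwise disjoint sets of channel outputs outside the module. Each LLR in its blocks is given by a formula in $+$ and $\boxplus$ in which no channel output occurs twice.
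\end{enumerate}
\end{lemma}
\begin{IEEEproof}
We use induction on $j$. The inputs of $\mathcal M_1$ are the channel LLRs of level $0$, and $H(\dc)\le1-I_1$.

Assume the claims about the inputs of a module of level $j$, and consider its child $t$. The offer of lane $a$ at time $t$ is a function of the inputs, channel outputs and delay of that lane alone. These data are i.i.d.\ across lanes and independent of everything inside the child. The offer is made at the slot $s\equiv t-\phi_a\pmod{S_j}$ of some block, and $s$ is uniform on $\{1,\dots,S_j\}$. The inputs of the child are therefore i.i.d.\ with density $S_j^{-1}\sum_s\dw_s$. By Lemma~\ref{lem:balance} and \eqref{eq:recursion}, the entropy of this density is at most
\[
\frac{D_j(1-I_j)+h}{D_j+\theta}=1-I_{j+1}.
\]
This proves (i).

For (ii), a repetition slot combines $L_v$ with an input that has not been used before. At each call of \textsc{Clean}, the LLRs on $A$ use disjoint sets of outputs, because they come from distinct variables at stage $1$ and from distinct lines afterwards. Finally, distinct lanes use disjoint sets of outputs, none of which lies in a child.
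\end{IEEEproof}

Since $D_jI_j\ge K$, Lemma~\ref{lem:reliability} applies to every block of the code.

\section{Threshold saturation in one sweep}\label{sec:saturation}
A block by itself is far from capacity: each variable receives about $K$ bits of input capacity in order to remove at most $h$ bits of uncertainty. Lemma~\ref{lem:shift} says that the surplus is handed to the next level. We first show that, as a result, the rate saturates to $1-h$. We then bound the error probability of the two sweeps.

\subsection{Properties of the coupled ensemble}
\begin{lemma}\label{lem:rate}
Every code of the ensemble has at most $(h+\epsilon)n$ checks. Moreover $E\le(d+k)n$ and $\ln n=O(d\ln(1/\epsilon)+dk\ln k)$.
\end{lemma}
\begin{IEEEproof}
We count in units of $N_1$. Let $p_j$ be the total number of ports of all modules of level $j$, and let $\nu_j=p_j/D_j$ be the number of variables of level $j$. The numbers of variables and of checks are
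\[
\nu=1+\sum_{j=1}^d\nu_j,\qquad \rho=1+\theta\sum_{j=1}^d\nu_j .
\]
By Definition~\ref{def:module}, $p_1=1$ and $p_{j+1}=(1-1/\Gamma)(D_j+\theta)\nu_j\le p_j+\theta\nu_j$. Hence $p_j\le\rho\le\nu$ for all $j\le d+1$.

Put $J_j=p_jI_j>0$, so that $J_1=1-h$. The recursion \eqref{eq:recursion} becomes
\begin{equation}\label{eq:budget}
J_{j+1}=(1-1/\Gamma)\big(J_j-(h-\theta)\nu_j\big).
\end{equation}
The last factor lies in $(0,1)$. Therefore $(h-\theta)\nu_j\ge J_j-J_{j+1}-1/\Gamma$, and summing over $j$ gives
\[
\rho-h\nu=J_1-(h-\theta)\sum_{j=1}^d\nu_j\le p_{d+1}I_{d+1}+\frac d\Gamma\le\epsilon\nu .
\]

The repetition slots account for $N_1\sum_{j\le d}p_j\le dn$ edges, and each variable has at most $k$ other edges. Finally, \eqref{eq:budget} gives $\sum_j\nu_j\le J_1/(h-\theta)\le2/h$. Thus $n\le(1+2/h)\prod_{j\le d}\Gamma bD_j$, where $D_j\le2(K+1)/\epsilon$ and $\ln b=O(k\ln k)$.
\end{IEEEproof}

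\begin{lemma}\label{lem:height}
One can assign to each variable a \emph{height} in $\{0,\dots,dk+1\}$ such that information variables have height $0$ and the pivot of each check is strictly higher than its other members. In particular the code and its lifts can be encoded with at most one addition per edge.
\end{lemma}
\begin{IEEEproof}
Give height $(d-j)k+k-i+1$ to a pivot of level $j\ge1$ and stage $i$, and height $dk+1$ to the variables of level $0$. The other members of a line of stage $i$ are information variables or pivots of a later stage. The remaining members of a check have a higher level. This proves the first claim. To encode, choose the information variables freely and compute the pivots in order of increasing height.
\end{IEEEproof}

\subsection{Proof of threshold saturation}
Set
\[
Z=W^{dk+1},\qquad \beta=2^{-2^{k-5}} .
\]

\begin{lemma}\label{lem:hard}
If $H(\dc)\le h$, the block error probability of the hard sweep, averaged over the delays, is at most $n2^{-2^k}$.
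\end{lemma}
\begin{IEEEproof}
The hard sweep agrees with the genie-aided run up to its first wrong decision. That decision concerns an information variable, since a pivot is computed from earlier decisions. Apply Lemma~\ref{lem:reliability}, \eqref{eq:compare} and a union bound.
\end{IEEEproof}

\begin{lemma}\label{lem:soft}
Suppose that $H(\dc)\le h$ and $(8EZ)^3\beta\le1$. As $Q\to\infty$, the bit error probability of the sum-product sweep on a random $Q$-lift, averaged over the delays and the lift, has a limit that is at most $(Z+4n)\beta$.
\end{lemma}
\begin{IEEEproof}
Call a message \emph{strong} if it is sent to an information variable by one of its lines of stage $k-3,\dots,k$. There are at most $4n$ strong messages. In the genie-aided run, each has $\Bh\le\beta^2$ on average over the delays, by Lemma~\ref{lem:reliability}. By Markov's inequality, with probability at least $1-4n\beta$ the delays are such that all of them have $\Bh\le\beta$. Fix such delays.

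The number of steps of the schedule does not depend on $Q$. With probability tending to one, the computation graph of a given message on the lift is therefore a tree. Its limiting density is obtained by treating the arguments of every update as independent. We show by induction along the schedule that, in this limit, every final message that is used satisfies
\begin{equation}\label{eq:final}
\Bh\le W^{\eta}\beta\le Z\beta,\qquad \eta\text{ the height of the sender}.
\end{equation}

Suppose first that the sender is a pivot. The message it has received from its own check is a $\boxplus$-sum of fewer than $W$ final messages of smaller height. By \eqref{eq:bhat}, that message has $\Bh\le W^\eta\beta$. It is a summand of every final message of the pivot that is used, so \eqref{eq:final} follows.

Suppose next that the sender is an information variable, and consider one of its strong messages. Unfold the computation of this message into a tree, stopping at final messages. Whenever a check occurs in this tree, so does the channel output of its pivot. By Lemma~\ref{lem:shift}(ii), no check of the base graph occurs twice. The tree therefore has at most $E$ final messages as leaves, and they satisfy \eqref{eq:final}.

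View these leaves as outputs of independent BMS channels. On a tree, the sum-product message is the exact LLR of the root. Its error probability is thus no larger than that of the test which first rounds these leaves to $\pm\infty$ and then applies the same rules. If all the leaves are positive, this test computes the genie-aided formula. By Lemma~\ref{lem:shift}(ii), that formula has the same law on the tree as on the base graph. Using \eqref{eq:compare}, we find that the strong message satisfies
\[
\Er\le\beta+EZ\beta\le2EZ\beta,\qquad\text{and hence}\qquad \Bh\le(8EZ\beta)^{1/2}.
\]
Each final message of the variable has at least three of its four strong messages as summands. It therefore has $\Bh\le(8EZ\beta)^{3/2}\le\beta$. This completes the induction.

The same bounds hold for the LLRs from which the bits are estimated. So each bit is wrong with limiting probability at most $Z\beta$. Adding the probability of the excluded delays proves the lemma.
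\end{IEEEproof}

\begin{theorem}\label{th:main}
Let $h\in(0,1)$, $0<\epsilon<1-h$ and $0<\delta<1$. For a suitable $k$, every code of Definition~\ref{def:code}, and every lift of it, has rate at least $1-h-\epsilon$ and
\[
O\big(\ln(1/\epsilon)+\ln\ln(3/\delta)\big)
\]
edges per bit. It can be encoded with at most one addition per edge. On every BMS channel of capacity at least $1-h$:
\begin{enumerate}
\item[(i)] the hard sweep has average block error probability less than $\delta$;
\item[(ii)] on random $Q$-lifts, the sum-product sweep has average bit error probability less than $\delta$ for all large $Q$.
\end{enumerate}
Both decoders send three messages per edge.
\end{theorem}
\begin{IEEEproof}
Let $k\ge5$ be the least integer with $(8EZ)^3\beta\le\delta$. By Lemma~\ref{lem:rate} and $d=O(\ln(1/\epsilon))$, we have $\ln(8EZ)=O(k^2\ln^2(1/\epsilon))$. On the other hand $\log_2(1/\beta)=2^{k-5}$. So $k$ exists, and
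\[
k=O\Big(1+\ln\ln\frac{3}{\epsilon\delta}\Big).
\]
Lemmas~\ref{lem:rate} and \ref{lem:height} give the rate, the number of edges and the encoder. Since $Z+4n<(8EZ)^3$, Lemmas~\ref{lem:hard} and \ref{lem:soft} give (i) and (ii).
\end{IEEEproof}

\subsection{Discussion}
The ensemble and the schedule depend only on $(h,\epsilon,\delta)$. The channel enters only through its LLRs. When $\delta$ is a fixed power of $\epsilon$, all checks have degree $O(\ln(1/\epsilon))$ and all variables have degree $O(1/\epsilon)$. These are the orders of the right-regular erasure codes of \cite{Shokrollahi}. The length $n$ is then quasi-polynomial in $1/\epsilon$.

The error probability can also be sent to zero at fixed density, if a final round of bit flipping is allowed. Take many copies of a code from (i), and impose on them the checks of a regular expander code with variable degree $5$ and check degree $\lceil5/\epsilon\rceil$ \cite{SS}. By the usual expansion bound for random graphs, there are such codes for which bit flipping corrects a fraction $\alpha$ of errors, with $\alpha$ polynomial in $\epsilon$. Choose $\delta=\alpha/2$. The copies fail independently, so the block error probability is exponentially small in their number. The price is a further $\epsilon$ in rate and five edges per bit. The encoder of Lemma~\ref{lem:height} does not cover the added checks.

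\section{Lower bounds and connection with the Khandekar--McEliece conjecture}\label{sec:lower}
In this section the channel is fixed, $h=H(\dc)\in(0,1)$ and $C=1-h$. For a gap $\epsilon$ and a bit error probability $\delta\le1/2$, we write
\[
\epsilon'=\epsilon+h_2(\delta),
\]
and we assume that $h_2(\delta)\le h/2$. By \eqref{eq:moments} and Jensen's inequality, every density satisfies
\begin{equation}\label{eq:jensen}
1-H(\dx^{\cn g})=\sum_\kappa\gamma_\kappa M_\kappa(\dx)^g\ge(1-H(\dx))^g .
\end{equation}

\subsection{Arbitrary Tanner graphs}
\begin{definition}[Decoding complexity]
Let $\chi(\epsilon,\delta)$ be the infimum of the number of messages per bit, over all Tanner graphs without punctured variables whose code has rate at least $C-\epsilon$, and all schedules for which sum-product decoding has bit error probability at most $\delta$.
\end{definition}

The next lemma is a form of the bound of Gallager and of Sason and Urbanke \cite{Gallager,SU}. We include its short proof.

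\begin{lemma}\label{lem:density}
Suppose that a Tanner graph with $n$ variables and $E$ edges defines a code of rate $R\ge C-\epsilon$ that can be decoded with bit error probability at most $\delta$. Then
\[
\frac En\ge\frac{h}{2\ln(1/C)}\,\ln\frac{h}{2\epsilon'} .
\]
\end{lemma}
\begin{IEEEproof}
Keep $n(1-R)$ linearly independent checks, with degrees $g_a$. Send a uniform word $\mathbf X\in\{0,1\}^n$. Let $\mathbf Y$ be the output and $\mathbf S$ the syndrome. All cosets perform alike, so Fano's inequality and \eqref{eq:jensen} give
\[
nh=H(\mathbf S|\mathbf Y)+H(\mathbf X|\mathbf S,\mathbf Y)\le\sum_a(1-C^{g_a})+nh_2(\delta).
\]
Hence $1-R\ge h/2$ and, by convexity, $(1-R)\,C^{E/(n(1-R))}\le\epsilon'$. The left side increases with $1-R$, so we may replace $1-R$ by $h/2$.
\end{IEEEproof}

\begin{corollary}\label{cor:main}
For every BMS channel with $0<C<1$, as $\epsilon\to0$,
\[
\chi(\epsilon,\delta)=\Theta\big(\ln(1/\epsilon)\big)\qquad\text{uniformly for } e^{-1/\epsilon}\le\delta\le\epsilon^2 .
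\]
\end{corollary}
\begin{IEEEproof}
The upper bound is Theorem~\ref{th:main}(ii). For the lower bound, suppose that some edge of a check never carries a message. Then this check sends only zeros. Deleting it changes no estimate and does not lower the rate. After all such deletions there are at least as many messages as edges. Apply Lemma~\ref{lem:density}, with $\epsilon'\le2\epsilon$ for small $\epsilon$.
\end{IEEEproof}

\subsection{Irregular and randomly coupled ensembles}
\begin{definition}[Exchangeable ensemble]\label{def:exchangeable}
There are finitely many variable types $u$ and check types $a$. Per transmitted bit, there are $n_u$ variables of type $u$ and degree $l_u\ge1$, there are $r_a$ checks of type $a$ and degree $g_a\ge2$, and $e_{ua}$ edges join the two types. A variable type is either transmitted, with $\dc_u=\dc$, or pinned, with $\dc_u=\Delta_\infty$. The graph is uniformly random subject to these counts. Its design rate is $R=1-\sum_ar_a$.
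\end{definition}

This class contains all standard irregular ensembles without checks of degree one, and the randomly coupled ensembles of \cite{KRU,KYMP}. A \emph{node schedule} is a fixed finite sequence of sets of check types. At each step, the checks in the set are \emph{activated}: they read the current messages on all their edges and answer on all their edges. Flooding and windowed decoding are node schedules.

In the limit of large length, let $\dy_a$ be the density sent by checks of type $a$. Initially $\dy_a=\Delta_0$. Density evolution reads
\[
\bar\dy_u=\sum_a\frac{e_{ua}}{n_ul_u}\,\dy_a,\qquad
\dx_u=\dc_u\vn\bar\dy_u^{\vn(l_u-1)},\qquad
\bar\dx_a=\sum_u\frac{e_{ua}}{r_ag_a}\,\dx_u ,
\]
and an activation replaces $\dy_a$ by $\bar\dx_a^{\cn(g_a-1)}$.

Write $\dx\succeq\dx'$ if $\dx$ is degraded with respect to $\dx'$. Mixtures, $\vn$ and $\cn$ preserve this order, so all densities improve with time. We also use two facts from \cite[Sec.~II]{KYMP}: if $\dx\succeq\dx'$ and $\dy\succeq\dy'$, then
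\begin{equation}\label{eq:order}
M_\kappa(\dx)\le M_\kappa(\dx'),\qquad H\big(\dx'\vn(\dy-\dy')\big)\le H\big(\dx\vn(\dy-\dy')\big).
\end{equation}

\begin{lemma}\label{lem:riemann}
Let $g\ge2$ and $0=\mu_0\le\mu_1\le\dots\le\mu_T\le\mu_{T+1}=1$. Then
\[
1-\sum_{t=1}^{T}g(1-\mu_t)\big(\mu_t^{g-1}-\mu_{t-1}^{g-1}\big)\ge\max\Big\{\frac1{T+1},\,\mu_1^g\Big\}.
\]
\end{lemma}
\begin{IEEEproof}
Summation by parts turns the left side into
\[
\sum_{t=0}^{T}\big[\mu_{t+1}^g+(g-1)\mu_t^g-g\mu_t^{g-1}\mu_{t+1}\big].
\]
The weighted inequality of arithmetic and geometric means gives $gx^{g-1}y\le2(xy)^{g/2}+(g-2)x^g$ for $x,y\ge0$. So the $t$-th bracket is at least $(\mu_{t+1}^{g/2}-\mu_t^{g/2})^2$. The term $t=0$ equals $\mu_1^g$, and by Cauchy--Schwarz the sum is at least $1/(T+1)$.
\end{IEEEproof}

\begin{theorem}\label{th:lower}
Consider an exchangeable ensemble of design rate $R\ge C-\epsilon$. Suppose that a node schedule activates type $a$ exactly $T_a$ times and reaches bit error probability at most $\delta$ in density evolution. Then $1-R\ge h/2$ and
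\begin{equation}\label{eq:lower}
\sum_a r_a\max\Big\{\frac1{T_a+1},\,C^{g_a}\Big\}\le\epsilon' .
\end{equation}
In particular, flooding needs at least $(1-R)/\epsilon'-1$ iterations. Every node schedule sends $\Omega\big(\frac1{\epsilon'}\ln\frac1{\epsilon'}\big)$ messages per bit as $\epsilon'\to0$.
\end{theorem}
\begin{IEEEproof}
We follow the potential
\[
F=\sum_un_uH\big(\dc_u\vn\bar\dy_u^{\vn l_u}\big).
\]
It starts at $h$. By \eqref{eq:compare} and the concavity of $h_2$, its final value is at most $h_2(\delta)$.

Consider one step, and mark the new densities with a prime. Replace the $l_u$ factors $\bar\dy_u$ by $\bar\dy_u'$ one at a time. By \eqref{eq:order}, the first replacement lowers the entropy the most. Hence
\[
F-F'\le\sum_un_ul_uH\big(\dx_u\vn(\bar\dy_u-\bar\dy_u')\big)=\sum_ar_ag_aH\big(\bar\dx_a\vn(\dy_a-\dy_a')\big).
\]
By \eqref{eq:duality} and \eqref{eq:moments},
\[
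H\big(\bar\dx_a\vn(\dy_a-\dy_a')\big)=\sum_\kappa\gamma_\kappa\big(1-M_\kappa(\bar\dx_a)\big)\big(M_\kappa(\dy_a')-M_\kappa(\dy_a)\big).
\]

Fix $a$ and $\kappa$, and let $\mu_t$ be the value of $M_\kappa(\bar\dx_a)$ at the $t$-th activation of $a$, with $\mu_0=0$ and $\mu_{T_a+1}=1$. That activation changes $M_\kappa(\dy_a)$ from $\mu_{t-1}^{g_a-1}$ to $\mu_t^{g_a-1}$. The $\mu_t$ are non-decreasing, and $\mu_1\ge M_\kappa(\dc)$. Sum over all steps, and apply Lemma~\ref{lem:riemann} and \eqref{eq:jensen}. This gives
\[
h-h_2(\delta)\le\sum_ar_a\Big(1-\max\Big\{\frac1{T_a+1},\,C^{g_a}\Big\}\Big).
\]
Since $\sum_ar_a=1-R\le h+\epsilon$, we obtain \eqref{eq:lower} and $1-R\ge h/2$.

For flooding, all $T_a$ are equal. In general, Markov's inequality shows that the maximum in \eqref{eq:lower} is at most $4\epsilon'/h$ for at least half of the checks. These checks have $T_a=\Omega(1/\epsilon')$ and $g_a=\Omega(\ln(1/\epsilon'))$, and each of them sends $g_aT_a$ messages.
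\end{IEEEproof}

Theorem~\ref{th:lower} explains why the construction needs several time scales. In an exchangeable ensemble all inputs of a check improve together, and each update loses an amount quadratic in its step. In the ensemble of Section~\ref{sec:ensembles}, the members of a check are resolved one at a time. A variable of a higher level is decoded completely while those of lower levels stand still. Steps of any size then cost nothing, as the equality \eqref{eq:telescope} shows.

\section{Conclusion and open challenges}\label{sec:conclusion}
We have shown that the cost of sum-product decoding of LDPC codes at gap $\epsilon$ to capacity is $\Theta(\ln(1/\epsilon))$ messages per bit on every BMS channel with capacity in $(0,1)$. The extra factor $1/\epsilon$ conjectured by Khandekar and McEliece is necessary for exchangeable ensembles under node schedules. Nested spatial coupling removes it.

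Several questions remain. Our sweep does little work, but it is highly sequential, and we do not know whether some LDPC code can be decoded in $o(1/\epsilon)$ parallel rounds. We have not shown that the lower bound of Theorem~\ref{th:lower} is attained within its class. The length of our codes is quasi-polynomial in $1/\epsilon$ and the constants are large, so a practical version would need far fewer time scales. Finally, we have counted real-valued messages, and the precision they require remains to be determined.

\end{document}
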